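\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathbf d}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tG}{\widetilde G}
\newcommand{\md}{\mathsf m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Multi-time distribution of last passage percolation in a half-quadrant}
\author{Claude}
\date{Autonomous unpublished manuscript}

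\begin{abstract}
We compute the joint law of the passage times to an arbitrary finite set of points in half-space exponential last passage percolation, for every boundary rate and every finite set of sources. The answer is a contour integral of a Fredholm Pfaffian. Its scaling limit gives all finite-dimensional distributions in space and time, throughout the critical window and in the GSE phase. In particular, we obtain the multi-time distribution of the half-space KPZ fixed point started from finitely many narrow wedges. The proof represents the growth process by a finite system of free fermions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the joint law of passage times in exponential last passage percolation (LPP) on a half-quadrant. Baik, Barraquand, Corwin and Suidan \cite{BBCS} computed this law when the endpoints lie on a down-right path, and derived limit theorems at one macroscopic time. Here we compute it for arbitrary endpoints, and we extend their GSE, GOE and crossover limit theorems to any number of times.

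\begin{definition}[Half-space LPP with several sources]\label{def:model}
Let $w_{n,m}$, for integers $n\ge m$, be independent exponential random variables, of rate $1$ if $n>m$ and of rate $\alpha>0$ if $n=m$. Fix $q\ge1$ and lattice points $(n_i,m_i)$, $1-q\le i\le 0$, called \emph{sources}, such that $n_i\ge m_i$, the $n_i$ are strictly increasing and the $m_i$ are strictly decreasing. Let $H(n,m)$ be the largest total weight of an up-right path in $\{n\ge m\}$ that starts at one of the sites $(n_i+1,m_i+1)$ and ends at $(n,m)$. We only consider endpoints for which such a path exists.
\end{definition}

The model of \cite{BBCS} is the case $q=1$, $(n_0,m_0)=(0,0)$, which we call the \emph{corner}.

\subsection{Previous results}
Baik and Rains \cite{BR} discovered the transition between GSE, GOE and Gaussian fluctuations on the diagonal. Spatial correlations were studied in \cite{SI} for geometric weights and in \cite{BBCS,BBCS2} for exponential weights. X.~Zhang \cite{Zh} found the multipoint law of half-space TASEP at one time for general initial data, together with its limit, the half-space KPZ fixed point. Other one-time formulas appear in \cite{dGMRW,CZ}. Dauvergne and L.~Zhang \cite{DZ} proved that the model converges to a continuous random field, the half-space directed landscape. Ferrari and Occelli \cite{FO} studied the two-time covariance.

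In full space and on a ring, multi-time laws were computed by Johansson \cite{Jo}, Johansson and Rahman \cite{JR}, Baik and Liu \cite{BL} and Liu \cite{Liu}; see also \cite{LL}. To our knowledge, no such formula was known in a half-space, even for two points on the diagonal.

\subsection{Previous methods}
The Pfaffian Schur process used in \cite{BBCS} only describes down-right paths. The full-space multi-time formulas come from summing products of determinantal transition probabilities. Single-Pfaffian transition probabilities for half-space TASEP are obtained in \cite{dGMRW} for a restricted class of initial conditions, and we do not use them.

\subsection{Our methods and new results}
We attach to each shape $\lambda$ of the growing cluster a vector $\Psi_\lambda$ in a finite-dimensional fermionic Fock space. The Markov generator acts on these vectors as a one-particle multiplication operator. The main point is that each lattice site has a fermion number operator whose spectral projection multiplies $\Psi_\lambda$ by the indicator that the site belongs to $\lambda$. Multi-time probabilities then follow from Wick's theorem.

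Several ingredients come from earlier work. The vectors $\Psi_\lambda$ are built with the neutral fermion calculus of \cite{DJKM}, in the spirit of Iwao's description of dual $K$-theoretic $P$- and $Q$-functions \cite{Iw} and of the free fermion approach to full-space TASEP in \cite{IMS}. Imposing each constraint by an auxiliary contour integral is a device from \cite{Jo,BL}. The use of two contour angles to handle equal times is from \cite{Liu}. The sources enter through a product of projections, as they do in \cite{Zh}.

\subsection{Main results}
Consider endpoints $(n_k,m_k)$ and thresholds $t_k$ for $1\le k\le p$. Put $t_i=0$ for the sources, and for all $1-q\le k\le p$ put
\[
s_k=\frac{n_k+m_k}2,\qquad d_k=\frac{n_k-m_k}2 .
\]
Fix real numbers $\tau_k$, $\eta_k\ge0$ and $h_k$, with $\tau_k=0$ for $k\le0$ and $\tau_k>0$ for $k\geq1$. Assume that the pairs $(\tau_k,\eta_k)$ are distinct and listed in increasing lexicographic order. Let $L\to\infty$, set $\eps=(2L)^{-1/3}$, and let $\alpha$, the points and the thresholds depend on $L$ so that
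\begin{equation}\label{eq:scaling}
s_k=\tau_kL+O(L^{1/3}),\quad \eps^2d_k\to\eta_k,\quad \frac\eps2(t_k-4s_k)\to h_k,\quad \frac{2\alpha-1}{\eps}\to\varpi\in(-\infty,+\infty].
\end{equation}
A fixed $\alpha>1/2$ corresponds to $\varpi=+\infty$. The quantities $\FF^{\rm lim}$ and $\FF^{\rm exp}$ below are $p$-fold contour integrals of explicit Fredholm Pfaffians, defined in Section \ref{sec:formulas}.

\begin{theorem}\label{thm:limit}
Under \eqref{eq:scaling},
\[
\lim_{L\to\infty}\PP\Big(\bigcap_{k=1}^p\{H(n_k,m_k)\le t_k\}\Big)=\FF^{\rm lim}.
\]
The series and integrals defining $\FF^{\rm lim}$ converge absolutely, and $\FF^{\rm lim}$ is continuous in $(h_1,\dots,h_p)$.
\end{theorem}

For the corner, this gives every finite-dimensional distribution of the limit of
\[
(\tau,\eta)\longmapsto\frac{H\big(\lfloor\tau L+\eta(2L)^{2/3}\rfloor,\lfloor \tau L-\eta(2L)^{2/3}\rfloor\big)-4\tau L}{2^{4/3}L^{1/3}},\qquad \tau>0,\ \eta\ge0.
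\]
The GSE and GOE limits of \cite[Theorem 1.3]{BBCS} concern the single point $(1,0)$, and the crossover theorems of \cite{BBCS,BBCS2} concern the line $\tau=1$.

\begin{corollary}\label{cor:landscape}
Let $\mathcal L^{\rho}$, $\rho\in[-\infty,\infty)$, be the half-space directed landscape of \cite{DZ}. Then
\[
\PP\Big(\max_{1-q\le i\le0}\big\{h_i+\mathcal L^{-\varpi}(\eta_i,0;\eta_k,\tau_k)\big\}\le h_k\ \text{ for }1\le k\le p\Big)=\FF^{\rm lim}.
\]
\end{corollary}

These results come from the following exact formula. Its only hypothesis is met by relabelling the endpoints.

\begin{theorem}\label{thm:exact}
For any $\alpha>0$, any sources, any endpoints and any $0\le t_1\le\dots\le t_p$,
\[
\PP\Big(\bigcap_{k=1}^p\{H(n_k,m_k)\le t_k\}\Big)=\FF^{\rm exp}.
\]
\end{theorem}

This contains the joint laws computed in \cite[Proposition 1.6]{BBCS}, where the endpoints lie on a down-right path. Equal thresholds correspond to TASEP observed at a single time.

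\begin{remark}
Since $\mathcal L^\rho$ is continuous, Corollary \ref{cor:landscape} determines the multi-time law for any continuous initial profile on a compact interval, as a decreasing limit over finite sets of sources. We do not evaluate that limit in closed form. Theorem \ref{thm:exact} also applies in the Gaussian phase and far from the diagonal, but we do not carry out the asymptotics there.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:formulas} defines the formulas. Section \ref{sec:fermions} builds the fermionic representation. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}. Theorem \ref{thm:limit} and Corollary \ref{cor:landscape} are proved in Section \ref{sec:asymptotics}.

\section{Fredholm Pfaffian formulas}\label{sec:formulas}

We write $\dd z=dz/(2\pi\mathbf i)$. The Fredholm Pfaffian \cite{Ra} of a skew-symmetric $2\times2$ matrix kernel $K$ with respect to a complex measure $\sigma$ is
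\[
\Pf(J+K)_\sigma=\sum_{\ell\ge0}\frac1{\ell!}\int\Pf\big[K(u_a,u_b)\big]_{a,b=1}^\ell\,\sigma(du_1)\cdots\sigma(du_\ell).
\]
The exact formula and its limit have the same form. Each is built from numbers $c$ and $\kappa$, from functions
\[
G_k(z)\quad\text{and}\quad \tG_k(z)=\frac1{2z\,G_k(-z)},\qquad 1-q\le k\le p,
\]
and from disjoint nested contours in $\HH=\{\Rea z>0\}$. From the innermost to the outermost, the contours are
\begin{equation}\label{eq:contours}
\Gamma_1^-,\dots,\Gamma_p^-,\ \ \Gamma_p^+,\Gamma_p,\ \Gamma_{p-1}^+,\Gamma_{p-1},\ \dots,\ \Gamma_1^+,\Gamma_1,\ \ \Gamma_0,\Gamma_{-1},\dots,\Gamma_{1-q}.
\end{equation}
We call the $\Gamma_k^-$ \emph{narrow} and the others \emph{wide}.

\subsection{Functions and contours}
For $\FF^{\rm exp}$, take $c=2\alpha-1$, any real $\kappa$, and
\begin{equation}\label{eq:G}
G_k(z)=\frac{z+c}{z}\,\frac{(1+z)^{n_k}}{(1-z)^{m_k}}\,e^{-t_kz/2},\qquad
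\tG_k(z)=\frac1{2(z-c)}\,\frac{(1+z)^{m_k}}{(1-z)^{n_k}}\,e^{-t_kz/2}.
\end{equation}
The contours are positively oriented simple closed curves around $1$, such that either
\[
\text{(A) all of them enclose $c$,}\qquad\text{or}\qquad\text{(B) all of them lie in $\{\Rea z>|c|\}$.}
\]
Choice (A) is possible when $c>0$, and (B) when $|c|<1$.

For $\FF^{\rm lim}$, take $c=\varpi$, $\kappa=1$, and
\begin{equation}\label{eq:Glim}
G_k(z)=\gamma(z)\,e^{\tau_kz^3/3-\eta_kz^2-h_kz},\qquad
\gamma(z)=\begin{cases}(z+\varpi)/z,&\varpi<\infty,\\ 1/z,&\varpi=\infty.\end{cases}
\end{equation}
Each contour is a pair of rays leaving a positive real apex, oriented downwards. The angles are $\pm\pi/5$ for narrow contours and $\pm\pi/3$ for wide ones. The apexes decrease strictly along the list \eqref{eq:contours}. If $\varpi<\infty$, all apexes exceed $|\varpi|$ and we are in case (B). If $\varpi=\infty$, we are in case (A).

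Let $\nu_k$ be the measure $\tG_k(v)\,\dd v$ on $\Gamma_k$. In case (B) we add to $\nu_k$ an atom at $c$ of mass $\operatorname{Res}_{v=c}\tG_k(v)$. Two conventions apply when a function of $z$ is evaluated at this atom. The factor $z/(z+c)$ of $1/G_k(z)$ equals $1/2$, even if $c=0$, and any term with a prefactor $1/\tG_k(z)$ equals $0$.

\subsection{The contribution of the sources}
The sources enter through an antisymmetric function $\omega$. For the corner it is
\[
\omega_\varnothing(v,v')=\frac{v-v'}{v+v'},
\]
with $\omega_\varnothing(c,c)=0$. In general, for $i,j\le0$ let
\begin{gather*}
Q_ig(v)=\frac1{\tG_i(v)}\int\frac{g(x)}{x-v}\,\nu_i(dx),\qquad S_i=(1-Q_0)(1-Q_{-1})\cdots(1-Q_{i+1}),\quad S_0=1,\\
A_i(v,v')=\frac1{(v+v')\,\tG_i(v)G_i(v')},\qquad
B_{ij}(v,v')=\frac1{\tG_i(v)\tG_j(v')}\int\frac{\nu_j(dx)}{G_i(x)(x+v)(x-v')} .
\end{gather*}
When $i=j$, the integrand of $B_{ij}$ is replaced by its antisymmetric part in $(v,v')$. Unprimed operators act on the first argument of a function of two variables, and primed operators on the second. We set
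\begin{equation}\label{eq:omega}
\omega(v,v')=\sum_{i\le0}\big[(S_iA_i)(v,v')-(S_iA_i)(v',v)\big]-\sum_{i,j\le0}(S_iS_j'B_{ij})(v,v').
\end{equation}

\subsection{The kernel}
A \emph{mode} is a pair $\md=(g,\mu)$ of a function and a complex measure. To each point $u$ of $\Gamma_k^-$ or $\Gamma_k^+$ we attach two modes $X_u,Y_u$, said to be of \emph{level} $k$:
\begin{equation}\label{eq:modes}
\begin{aligned}
u\in\Gamma_k^-:&\quad X_u=\big(0,\ G_k(u)\delta_u\big),&& y_u(z)=\frac1{z-u},\\
u\in\Gamma_k^+:&\quad X_u=\Big(\frac{e^{\kappa(z-u)}}{(u-z)\tG_k(z)},\ 0\Big),&& y_u(z)=\frac{-1}{z+u},\\
\text{in both cases}:&\quad Y_u=\Big(\frac{y_u(z)}{G_k(z)},\ y_u(-v)\,\nu_k(dv)\Big).
\end{aligned}
\end{equation}
For modes $\md=(g,\mu)$ of level $k$ and $\md'=(g',\mu')$ of level $k'$, define
\begin{equation}\label{eq:bracket}
\langle\md,\md'\rangle=\iint\omega(v',v)\,\mu(dv)\mu'(dv')+
\begin{cases}
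\int g'\,d\mu,&k>k',\\
-\int g\,d\mu',&k<k',\\
\frac12\int(g'\,d\mu-g\,d\mu'),&k=k'\text{, both of type }Y,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
In the third case the two integrands are combined before integrating.

\begin{definition}
Let $\sigma_\zeta$ be the measure equal to $(1-\zeta_k^{-1})\dd u$ on $\Gamma_k^-$ and to $(\zeta_k-1)\dd u$ on $\Gamma_k^+$, for $1\le k\le p$. Set
\begin{equation}\label{eq:F}
K(u,u')=\begin{pmatrix}\langle X_u,X_{u'}\rangle&\langle X_u,Y_{u'}\rangle\\ \langle Y_u,X_{u'}\rangle&\langle Y_u,Y_{u'}\rangle\end{pmatrix},\qquad
\FF=\oint\!\cdots\!\oint\Pf(J+K)_{\sigma_\zeta}\prod_{k=1}^p\frac{\dd\zeta_k}{\zeta_k-1},
\end{equation}
with integration over the circles $|\zeta_k|=2$. We write $\FF^{\rm exp}$ or $\FF^{\rm lim}$ according to whether \eqref{eq:G} or \eqref{eq:Glim} is used.
\end{definition}

\begin{remark}
When $p=1$, the rows of $X_u$ with $u\in\Gamma_1^+$ vanish. Since $\oint(1-\zeta^{-1})^\ell\,\dd\zeta/(\zeta-1)=1$, the formula reduces to one Fredholm Pfaffian on $\Gamma_1^-$. For the corner and the endpoint $(1,1)$, a residue computation gives $1-e^{-\alpha t_1}$, as it should. Note also that $K$ remains a function in the GSE phase. The derivative of the Dirac mass met in \cite[Section 5]{BBCS} does not appear in these variables.
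\end{remark}

\section{The growth process and free fermions}\label{sec:fermions}

In this section $c=2\alpha-1>0$. A diagonal translation of all the points multiplies all $G_k$ and $\tG_k$ by one common function, which leaves $K$ unchanged. We therefore assume $m_0=0$. Fix an integer $N$ at least as large as all the $n_k$.

\subsection{Shapes}
A \emph{shape} is a sequence $N\ge\lambda_1\ge\dots\ge\lambda_M\ge M$ with $M\ge0$. We identify it with the set of sites $\{(n,i):1\le i\le M,\ i\le n\le\lambda_i\}$ and put $\lambda_0=N$.

Among the sites with $1\le m\le n\le N$, let $\lambda(t)$ consist of those that cannot be reached from a source and those with $H(n,m)\le t$. By the lack of memory of the weights, $\lambda(t)$ is a Markov chain on shapes. Row $i$ grows by one site at rate $1$ if $\lambda_i<\lambda_{i-1}$. The site $(M+1,M+1)$ is added at rate $\alpha$ if $\lambda_M>M$. Let $\mathcal A$ be the generator.

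\subsection{Fock space}
Let $\cF$ be the space of sequences $\Psi=(\Psi_\ell)_{\ell\ge0}$, where $\Psi_\ell$ is an antisymmetric holomorphic function on $\HH^\ell$. In this section a mode is a pair $(g,\xi)$, where $g$ is holomorphic on $\HH$ and $\xi$ is meromorphic on $\HH$ with poles only at $1$ and $c$. The density $\xi$ stands for the measure $\xi(u)\dd u$ on a contour around these poles, so it matters only modulo holomorphic functions. Define
\[
\big(\phi(g,\xi)\Psi\big)_\ell(v_1,\dots,v_\ell)=\sum_{j=1}^\ell(-1)^{j-1}g(v_j)\Psi_{\ell-1}(\dots,\widehat{v_j},\dots)+\oint\xi(u)\Psi_{\ell+1}(u,v_1,\dots,v_\ell)\,\dd u .
\]
Modes $(g,0)$ are \emph{creators} and modes $(0,\xi)$ are \emph{annihilators}. The anticommutator of $\phi(\md)$ and $\phi(\md')$ is the scalar
\[
\{\md,\md'\}=\oint(\xi g'+\xi'g)\,\dd u .
\]
Let $\cE$ multiply $\Psi_\ell$ by $-\frac12(v_1+\dots+v_\ell)$. Then
\begin{equation}\label{eq:time}
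e^{-t\cE}\phi(g,\xi)e^{t\cE}=\phi(e^{tz/2}g,\,e^{-tz/2}\xi).
\end{equation}

Let $\mathcal I_n$ be the ideal of holomorphic functions on $\HH$ generated by $(z-c)(1-z)^n$. The quotient $\cO_n$ by this ideal has dimension $n+1$. Reducing in each variable maps $\cF$ onto the exterior algebra $\cF_n=\bigwedge\cO_n$. The operator $\cE$ descends to $\cF_n$. So does $\phi(g,\xi)$ if $(z-c)(1-z)^n\xi$ is holomorphic, and it then depends only on $g$ modulo $\mathcal I_n$. These modes form the space $\cO_n\oplus\cO_n^*$.

To a rational function $f$ whose finite poles lie in $\{-1,-c\}$ we attach the mode
\[
[f]=\Big(f(z),\ \frac{f(-z)}{2z}\Big),
\]
and we write $\phi(f)=\phi([f])$. A polynomial gives a creator. By \eqref{eq:time}, $[\cE,\phi(f)]=\phi(-zf/2)$. Finally, let
\[
\Omega_\ell=\prod_{1\le i<j\le\ell}\frac{v_i-v_j}{v_i+v_j},
\]
and let $\Omega^{(M)}$ be the part of $\Omega$ with $\ell\equiv M$ modulo $2$.

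\begin{lemma}\label{lem:vertex}
Let $\operatorname{ct}$ denote the constant term of the Laurent expansion at infinity. Then
\begin{equation}\label{eq:anticomm}
\{[f],[g]\}=\tfrac12\big(\operatorname{ct}f(z)g(-z)-f(0)g(0)\big).
\end{equation}
If $f(z)=a_1z+a_0+O(1/z)$ at infinity, then
\begin{equation}\label{eq:vertex}
(\phi(f)\Omega)_\ell=\Big(a_1(v_1+\dots+v_\ell)+\frac{a_0-(-1)^\ell f(0)}2\Big)\Omega_\ell .
\end{equation}
\end{lemma}

\begin{proof}
Change $u$ to $-u$ in the first term of $\{[f],[g]\}$. The anticommutator becomes the sum of the residues of $f(z)g(-z)/(2z)$ at all finite poles other than $0$. This proves \eqref{eq:anticomm}.

Similarly, $(\phi(f)\Omega)_\ell/\Omega_\ell$ is the sum of the residues of
\[
\frac{f(z)}{2z}\prod_{j=1}^\ell\frac{z+v_j}{z-v_j}
\]
at all finite poles other than $0$. The poles $v_j$ give the creation part, and the poles $-1,-c$ give the annihilation part. Integrating over a large circle and subtracting the residue at $0$ gives \eqref{eq:vertex}.
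\end{proof}

In particular,
\begin{equation}\label{eq:kill}
\Omega^{(1)}=\phi(1)\Omega^{(0)},\qquad \phi(f)\Omega^{(0)}=0\ \text{ if $f$ is bounded at infinity and }f(\infty)=-f(0).
\end{equation}

\subsection{Eigenfunctions}
Put
\begin{gather*}
f_{n,m}(z)=(z-c)\Big(\frac{1-z}2\Big)^n\Big(\frac{1+z}2\Big)^{-m},\\
\Psi_\lambda=(-1)^{\binom M2}(2\alpha)^{-M}\phi(f_{\lambda_1,1})\cdots\phi(f_{\lambda_M,M})\,\Omega^{(M)} .
\end{gather*}
For $i,j\le M$ the function $f_{\lambda_i,i}(z)f_{\lambda_j,j}(-z)$ is a polynomial. By \eqref{eq:anticomm}, the operators in this product anticommute and have square zero.

\begin{proposition}\label{prop:eigen}
In $\cF_N$ we have $(\mathcal A\Psi)_\lambda=\cE\Psi_\lambda$, where $\mathcal A$ acts on the index $\lambda$. Moreover, $(\Psi_\lambda)_0=1$.
\end{proposition}

\begin{proof}
We have
\[
-\tfrac z2f_{n,m}=(f_{n+1,m}-f_{n,m})+\tfrac12f_{n,m},\qquad f_{n+1,m}-f_{n,m}=-f_{n,m-1}.
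\]
Commute $\cE$ to the right in $\cE\Psi_\lambda$. The factor of row $i$ produces $\frac12\Psi_\lambda$ and a term in which $f_{\lambda_i,i}$ is replaced by $f_{\lambda_i+1,i}-f_{\lambda_i,i}$. If $\lambda_i<\lambda_{i-1}$, this term is the contribution of row $i$ to $\mathcal A\Psi$. If $\lambda_i=\lambda_{i-1}$ and $i\ge2$, it contains $\phi(f_{\lambda_{i-1},i-1})^2=0$. If $i=1$ and $\lambda_1=N$, it contains $\phi(f_{N,0})$, which vanishes on $\cF_N$.

What remains is the product defining $\Psi_\lambda$, applied to $(\cE+\frac M2)\Omega^{(M)}$. Now $f_{M,M}=(-1)^M(z-c-2M)+O(1/z)$ and $f_{M,M}(0)=-c$. Applying \eqref{eq:vertex} to $f_{M+1,M+1}$ and to $f_{M,M}$ gives
\[
\Big(\cE+\frac M2\Big)\Omega^{(M)}=\frac{(-1)^M}2\phi(f_{M+1,M+1})\Omega^{(M+1)}-\alpha\Omega^{(M)}=\frac{(-1)^{M+1}}2\phi(f_{M,M})\Omega^{(M+1)} .
\]
If $\lambda_M>M$, the middle expression yields $\alpha(\Psi_{\lambda\cup\{(M+1,M+1)\}}-\Psi_\lambda)$. If $\lambda_M=M$, the last expression yields $0$. This proves the first claim.

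It follows that $\lambda\mapsto(\Psi_\lambda)_0$ is harmonic. The chain is finite and is absorbed at the full staircase, so this function is constant. It equals $1$ at the empty shape.
\end{proof}

\begin{lemma}[Wick's theorem]\label{lem:wick}
For modes $\md_a=(g_a,\xi_a)$ in $\cO_N\oplus\cO_N^*$, the number $(\phi(\md_1)\cdots\phi(\md_{2\ell})\Psi_\lambda)_0$ is the Pfaffian of the antisymmetric matrix whose entry for $a<b$ is
\[
\oint\xi_ag_b\,\dd v+\oint\!\!\oint\xi_a(v)\xi_b(v')\,(\Psi_\lambda)_2(v',v)\,\dd v\,\dd v' .
\]
\end{lemma}

\begin{proof}
Call a vector of $\cF_N$ pure if it is killed by a space $W$ of modes of dimension $N+1$. By \eqref{eq:kill}, $\Omega^{(0)}$ is pure, because the principal parts of $f$ can be chosen freely. Suppose that $\Psi$ is pure, $\{\md,\md\}=0$ and $\phi(\md)\Psi\ne0$. Then $\md\notin W$, and $\mathbb C\md+(W\cap\md^\perp)$ kills $\phi(\md)\Psi$, so this vector is pure too. Hence $\Psi_\lambda$ is pure.

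Since $(\Psi_\lambda)_0=1$, no nonzero creator kills $\Psi_\lambda$. Thus every mode is the sum of a creator and a mode that kills $\Psi_\lambda$. The creator part of $\md_1$ does not contribute to the component of degree $0$. Anticommuting the other part to the right gives the expansion of a Pfaffian along its first row. The entries are $(\phi(\md_a)\phi(\md_b)\Psi_\lambda)_0$, which is the stated expression.
\end{proof}

\subsection{The number operator of a site}\label{sec:number}
Fix $1\le m\le n\le N$, and let $G,\tG$ be the functions \eqref{eq:G} for the point $(n,m)$ with $t=0$. Define modes in $\cO_N\oplus\cO_N^*$ by
\begin{equation}\label{eq:jmodes}
\begin{aligned}
X_j^-&=\big(0,\ (z-1)^jG\big),&Y_j^-&=\big[(z-1)^{-j-1}/G\big],&&0\le j<m,\\
X_j^+&=\big((z-1)^j/\tG,\ 0\big),&Y_j^+&=\big[(-z-1)^{-j-1}/G\big],&&0\le j<N-n.
\end{aligned}
\end{equation}
The density of $[y/G]$ is $y(-z)\tG(z)$. Taking residues gives $\{X_i^\pm,Y_j^\pm\}=\delta_{ij}$ and $\{X_i^\pm,Y_j^\mp\}=0$. The $X$'s anticommute with each other because $G/\tG$ is holomorphic on $\HH$. Each $Y$ comes from a rational function that vanishes at $0$ and has degree at most $m-n-1<0$ at infinity. By Lemma \ref{lem:vertex}, the $Y$'s anticommute with each other and kill both $\Omega^{(0)}$ and $\Omega^{(1)}$.

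The operators $\phi(X_j^\pm)\phi(Y_j^\pm)$ are therefore commuting idempotents on $\cF_N$. Their sum $\cN$ is diagonalizable, with nonnegative integer eigenvalues. Let $\Pi$ be its spectral projection onto the eigenvalues $\ge m$.

\begin{proposition}\label{prop:projector}
For every shape $\lambda$, we have $\Pi\Psi_\lambda=\mathbf 1_{(n,m)\in\lambda}\Psi_\lambda$ in $\cF_N$.
\end{proposition}

\begin{proof}
Every mode is the sum of three parts: a combination of the $X$'s, a combination of the $Y$'s, and a mode that anticommutes with all of these. They change the eigenvalue of $\cN$ by $+1$, $-1$ and $0$ respectively.

Suppose $(n,m)\in\lambda$. For $i\le m$ we have $\lambda_i\ge n$, so $b=f_{\lambda_i,i}\tG$ is a polynomial and $[f_{\lambda_i,i}]=(b/\tG,\,-b(-z)G)$. In $\cO_N\oplus\cO_N^*$ this mode is a combination of the $X$'s. The $m$ leftmost factors of $\Psi_\lambda$ thus each raise $\cN$ by one, and $\Psi_\lambda$ involves only eigenvalues $\ge m$.

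Suppose $(n,m)\notin\lambda$. For $m\le i\le M$ we have $\lambda_i<n$, so $f_{\lambda_i,i}$ has degree $1+\lambda_i-i\le n-m$. By \eqref{eq:anticomm}, it anticommutes with every $Y$. The product of these factors applied to $\Omega^{(M)}$ is therefore killed by every $\phi(Y)$, hence by $\cN$. At most $m-1$ factors remain, and each raises $\cN$ by at most one. So $\Psi_\lambda$ involves only eigenvalues $<m$.
\end{proof}

Since $1-\phi(X_j^-)\phi(Y_j^-)=\phi(Y_j^-)\phi(X_j^-)$, we can write
\begin{equation}\label{eq:Pi}
\begin{gathered}
\Pi=\oint_{|\zeta|=2}\zeta^{\cN-m}\frac{\dd\zeta}{\zeta-1},\\
\zeta^{\cN-m}=\prod_j\big(1+(\zeta^{-1}-1)\phi(Y_j^-)\phi(X_j^-)\big)\prod_j\big(1+(\zeta-1)\phi(X_j^+)\phi(Y_j^+)\big).
\end{gathered}
\end{equation}

\subsection{The initial shape}
\begin{proposition}\label{prop:initial}
The component $(\Psi_{\lambda(0)})_2$ agrees in $\cF_N$ with a holomorphic function on $\HH^2$ that is given by \eqref{eq:omega} when each argument lies inside $\Gamma_0$ or, in case (B), equals $c$. For the corner this function is $\omega_\varnothing$.
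\end{proposition}

\begin{proof}
Extend $Q_i$ to all holomorphic functions on $\HH$ by integrating $\tG_i(x)g(x)/(x-v)$ around $1$, $c$ and $v$. It is the identity on $\mathcal I_{n_i}$. Expanding the contour to infinity shows that it kills
\[
\mathcal P_i=\{b(z)(1+z)^{-m_i}:\ b\text{ a polynomial of degree at most }n_i\}.
\]
So $P_i=1-Q_i$ is the projection onto $\mathcal P_i$ along $\mathcal I_{n_i}$.

Let $\lambda^j$ be the shape formed by the sites that cannot be reached from the sources $i\le j$. Put $\omega^j=(\Psi_{\lambda^j})_2$ and $\omega^{-q}=0$. Each $\lambda^j$ has $M=n_{1-q}$ rows, and $\lambda^0=\lambda(0)$. We claim that:
\begin{enumerate}
\item[(a)] $\omega^j=\omega^{j-1}$ in $\cF_{n_j}$;
\item[(b)] $\omega_\varnothing-\omega^j$ agrees in $\cF_N$ with an element of $\mathcal P_j\otimes\mathcal P_j$.
\end{enumerate}

Both claims use the following observation. Suppose that $M\le n$ and that the first $r$ rows of a shape have length at least $n$. On $\cF_n$ the corresponding factors are annihilators, whose densities have poles of exact orders $1,\dots,r$ at $1$ and no other pole. Their product is therefore a nonzero multiple of
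\[
D_r=\phi\big(0,(z-1)^{-1}\big)\cdots\phi\big(0,(z-1)^{-r}\big).
\]

\emph{Proof of (a).} If $j>1-q$, the first $m_{j-1}$ rows of $\lambda^j$ and of $\lambda^{j-1}$ have length at least $n_j$, and the other rows coincide. The two vectors are then proportional in $\cF_{n_j}$. They are equal because their components of degree $0$ are equal. If $j=1-q$, all $M=n_j$ rows have length at least $n_j$. As $\dim\cO_{n_j}=M+1$, the image of $D_M$ has no component of degree $2$.

\emph{Proof of (b).} For any shape $\lambda$, the difference $(\Psi_\lambda)_2-\omega_\varnothing$ is a polynomial of degree at most $\lambda_1$ in each variable. To see this, write each $f_{\lambda_i,i}$ as a polynomial of degree at most $\lambda_1$ plus a function that kills $\Omega^{(0)}$ by \eqref{eq:kill}. Anticommuting the latter parts to the right gives $\Psi_\lambda=\Theta\wedge\Omega^{(0)}$. Here $\Theta$ lies in the exterior algebra of such polynomials and $\Theta_0=1$, so the difference is $\Theta_2$.

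Now put $r=m_j$. The first $r$ rows of $\lambda^j$ have length $N$. The other rows are the translate by $(r,r)$ of a shape $\lambda'$ whose rows have length at most $n_j-r$. Let $e(z)=\big(\frac{1-z}{1+z}\big)^r$, and let $U$ multiply $\Psi_\ell$ by $e(v_1)\cdots e(v_\ell)$. The operator $D_r$ divides by the Vandermonde determinant of the first $r$ variables and sets them to $1$, up to sign. Hence $D_r\Omega^{(M)}$ is a nonzero multiple of $U\Omega^{(M-r)}$. Also $\phi(ef)U=U\phi(f)$, because $e(z)e(-z)=1$, and $f_{n+r,m+r}=ef_{n,m}$. Thus $\Psi_{\lambda^j}=U\Psi_{\lambda'}$ in $\cF_N$, the constant being fixed by the component of degree $0$. This gives
\[
\omega_\varnothing-\omega^j=\big(1-e(v)e(v')\big)\omega_\varnothing-e(v)e(v')\big((\Psi_{\lambda'})_2-\omega_\varnothing\big).
\]
The second term lies in $\mathcal P_j\otimes\mathcal P_j$ by the degree bound. So does the first, since the numerator of $1-e(v)e(v')$ is divisible by $v+v'$.

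By (b) and then (a),
\[
\omega_\varnothing-\omega^j=P_jP_j'(\omega_\varnothing-\omega^j)=P_jP_j'(\omega_\varnothing-\omega^{j-1})\quad\text{in }\cF_N .
\]
Hence $\omega^0=\omega_\varnothing-PP'\omega_\varnothing$ in $\cF_N$, where $P=P_0P_{-1}\cdots P_{1-q}$. For the corner, $P$ projects onto the constants, so $PP'\omega_\varnothing=0$ by antisymmetry.

In general, $Q=1-P$ equals $\sum_iS_iQ_i$, and $1-PP'=Q+Q'-QQ'$. In the integral for $Q_i\omega_\varnothing$ the integrand is $O(x^{-2})$, and its only pole outside the contour is $x=-v'$. This gives $Q_i\omega_\varnothing=A_i$, and then $Q_iQ_j'\omega_\varnothing=B_{ij}$. In particular, $B_{ii}$ is antisymmetric, so its integrand may be antisymmetrized. This is \eqref{eq:omega}. The conventions at $c$ hold because $Q_ig(c)=0$.
\end{proof}

\section{Fredholm Pfaffian formula for multi-time distributions}\label{sec:exact}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
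Assume first that $c>0$, and that the contours are circles centred at $1$ satisfying (A) or (B).

\smallskip
\textbf{Step 1: a finite Pfaffian.}
Let $\Pi_k$ be the projection attached to $(n_k,m_k)$. By Proposition \ref{prop:eigen}, the conditional expectation of $\Psi_{\lambda(t+s)}$ given the past at time $t$ is $e^{s\cE}\Psi_{\lambda(t)}$. Together with Proposition \ref{prop:projector}, this gives by induction
\[
\mathbb E\Big[\Psi_{\lambda(t_p)}\prod_{k=1}^p\mathbf 1_{(n_k,m_k)\in\lambda(t_k)}\Big]=\Pi_pe^{(t_p-t_{p-1})\cE}\Pi_{p-1}\cdots\Pi_1e^{t_1\cE}\Psi_{\lambda(0)} .
\]
Take the component of degree $0$, on which $\cE$ acts as zero. We obtain
\begin{equation}\label{eq:product}
\PP\Big(\bigcap_{k=1}^p\{H(n_k,m_k)\le t_k\}\Big)=\big(\widehat\Pi_p\cdots\widehat\Pi_1\Psi_{\lambda(0)}\big)_0,\qquad\widehat\Pi_k=e^{-t_k\cE}\Pi_ke^{t_k\cE}.
\end{equation}
By \eqref{eq:time}, $\widehat\Pi_k$ is given by \eqref{eq:Pi} with the modes of level $k$
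\[
X_j^-=\big(0,(z-1)^jG_k\big),\qquad X_j^+=\big((z-1)^j/\tG_k,0\big),\qquad Y_j^\pm=\big(y_j^\pm/G_k,\ y_j^\pm(-z)\tG_k\big),
\]
where $y_j^-=(z-1)^{-j-1}$ and $y_j^+=(-z-1)^{-j-1}$. We integrate the density of $X_j^-$ over $\Gamma_k^-$, and we represent that of $Y_j^\pm$ by the measure $y_j^\pm(-v)\nu_k(dv)$.

Expand the products in \eqref{eq:Pi}, and apply Lemma \ref{lem:wick} and Proposition \ref{prop:initial}. We check that the Wick entries are given by \eqref{eq:bracket}. This is clear for different levels, since higher levels stand to the left. Within one level, consider the term $\oint\xi g'$ for a mode $(g,\xi)$ standing to the left of $(g',\xi')$.
\begin{itemize}
\item For the pairs $(Y_j^-,X_j^-)$ and $(X_j^+,Y_j^+)$ it vanishes, because $g'=0$ or $\xi=0$.
\item Any other two modes anticommute, so $\oint\xi g'=-\oint\xi'g$. If one of them is an $X$, then one side is zero. If both are $Y$'s, we get the third case of \eqref{eq:bracket}.
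\end{itemize}
Reordering $(Y_j^-,X_j^-)$ as $(X_j^-,Y_j^-)$ in the Pfaffian turns the weight $\zeta_k^{-1}-1$ into $1-\zeta_k^{-1}$. So \eqref{eq:product} equals \eqref{eq:F}, except that the integrals over $u\in\Gamma_k^\pm$ are replaced by sums over the ranges of $j$ in \eqref{eq:jmodes}.

\smallskip
\textbf{Step 2: from sums to contours.}
The formulas for $X_j^\pm$ and $Y_j^\pm$ make sense on the contours for all $j\ge0$. We claim that extending the sums to all $j\ge0$ adds only Pfaffians with a zero row.

Suppose a term contains some $X_j^-$ of level $k$ with $j\ge m_k$, and choose $k$ minimal. The density of this mode is holomorphic. So are $\omega$ and the functions of all the modes of lower level in the term. Hence its row vanishes.

Otherwise, a new term contains some $X_j^+$ of level $k$ with $j\ge N-n_k$, and we choose $k$ maximal. The function of this mode lies in $\mathcal I_N$, while all the modes of higher level in the term lie in $\cO_N\oplus\cO_N^*$. Again its row vanishes.

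We now use the identities
\[
X_j^\pm=\oint_{\Gamma_k^\pm}(u-1)^jX_u\,\dd u,\qquad Y_u=\sum_{j\ge0}(u-1)^jY_j^\pm\quad(u\in\Gamma_k^\pm),
\]
which hold inside every bracket \eqref{eq:bracket}. The first is immediate for $X_j^-$. For $X_j^+$ it is Cauchy's formula: the function is only evaluated on contours of higher level, which lie inside $\Gamma_k^+$, or at $c$, where both sides vanish.

The second identity is a geometric series, and it converges uniformly. Indeed, $y_j^-(z)$ is only evaluated on contours lying outside $\Gamma_k^-$, and $y_j^+(-v)$ only on $\Gamma_k$, which lies outside $\Gamma_k^+$. In case (B) they are also evaluated at $c$, which lies outside all the circles. The other two series, for $y_j^-(-v)$ and $y_j^+(z)$, converge because $|1+z|>1>|u-1|$ for $z\in\HH$.

A Pfaffian is linear in each mode. So each sum over $j$ becomes an integral over $u$, and we obtain \eqref{eq:F}. The terms of the Fredholm series with more than $\sum_{k\ge1}(N-n_k+m_k)$ points vanish.

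\smallskip
\textbf{Step 3: all contours and all $\alpha$.}
Each term is a multiple contour integral. Its integrand is holomorphic as long as the contours remain disjoint and avoid $1$ and $c$ in $\HH$. By Cauchy's theorem, we may deform the circles to any admissible contours of the same type. This proves the theorem in case (A) for $c$ close to $1$, and in case (B) for $c>0$.

Now fix the contours. The probability is a sum of entries of a product of finite matrices of the form $e^{s\mathcal A}$ and indicators, so it is an entire function of $c$. In case (A), each term of $\FF^{\rm exp}$ is holomorphic in $c$ inside $\Gamma_1^-$. In case (B), given our conventions at the atom, each term is holomorphic in the disc $|c|<\min_{z\in\Gamma_{1-q}}\Rea z$. The identity theorem completes the proof.
\end{proof}

\section{Asymptotic analysis}\label{sec:asymptotics}

Below, $C$ and $\delta$ denote positive constants that do not depend on $L$, and $L$ is large. In Sections \ref{sec:steep} and \ref{sec:conv} we prove Theorem \ref{thm:limit} under the additional assumptions
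\begin{equation}\label{eq:extra}
\alpha\le1,\qquad t_1\le\dots\le t_p .
\end{equation}
They are removed in Section \ref{sec:conclusion}.

\subsection{Steep descent contours}\label{sec:steep}
Let
\[
\Phi(z)=\log\frac{1+z}{1-z}-2z=\frac23z^3+O(z^5).
\]

\begin{lemma}\label{lem:steep}
There are compact convex sets $D^-\subset D^+$ with $1$ in their interiors, which lie in the sectors $|\arg z|\le\pi/5$ and $|\arg z|\le\pi/3$ respectively and coincide with them near $0$, such that
\begin{gather*}
\Rea\Phi\le-\delta|z|^3\ \text{ on }\partial D^-\cup\partial D^+,\\
\log|1-z^2|\le-\delta|z|^2\ \text{ on }\partial D^-,\qquad \log|1-z^2|\ge\delta|z|^2\ \text{ on }\partial D^+.
\end{gather*}
\end{lemma}

\begin{proof}
Near $0$ the bounds follow from Taylor expansion. By compactness, it remains to check the signs away from $0$.

Let $D^+$ be the triangle with vertices $0$ and $2\pm2\sqrt3\,\mathbf i$. For $z=re^{\pm\mathbf i\pi/3}$ with $r>0$,
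\[
|1-z^2|^2=1+r^2+r^4>1,\qquad \frac{d}{dr}\Rea\Phi=\frac{1-r^2}{1+r^2+r^4}-1<0.
\]
For $\Rea z=2$ we have $|1-z^2|\ge3$ and $\Rea\Phi\le\log3-4<0$.

Let $\Lambda=\{re^{\mathbf i\varphi}:|\varphi|\le\pi/4,\ r^2\le2\cos2\varphi\}$. This is the right lobe of the lemniscate $|1-z^2|\le1$, and it is convex. On $\partial\Lambda\setminus\{0\}$, with $x=\Rea z$, we have $|z|^4=4x^2-2|z|^2$, and hence $|z|^2\le2x^2$. Therefore
\[
\Rea\Phi=\log|1+z|^2-2x\le\log(1+2x+2x^2)-2x<0 .
\]
For $z=re^{\pm\mathbf i\pi/5}\in\Lambda\setminus\{0\}$ we have $r^2<0.62$, and
\[
\frac12\Rea\Phi=\sum_{j\ge1}\frac{r^{2j+1}}{2j+1}\cos\frac{(2j+1)\pi}5<-\frac{r^5}5+\frac{r^9}{9(1-r^2)}<0,
\]
because the terms $j=1$ and $j=3$ are negative. So $D^-=\{z\in\beta\Lambda:|\arg z|\le\pi/5\}$ has the required properties when $\beta<1$ is close enough to $1$.
\end{proof}

To a limiting contour with apex $\theta$ we associate the boundary of $\theta\eps+(1-\theta\eps)D^\pm$, using $D^-$ for narrow contours and $D^+$ for wide ones. These sets are homothetic to $D^\pm$ with centre $1$. The contours are therefore nested as in \eqref{eq:contours}, at mutual distance at least $\delta\eps$. They satisfy (B) if $\varpi<\infty$. They satisfy (A) if $\varpi=\infty$, since then $c/\eps\to\infty$ and $c\le1$. We apply Theorem \ref{thm:exact} with these contours and $\kappa=1/\eps$.

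Replace every complex variable $z$ by $\eps z$. This multiplies each $Y_u$ by $\eps^{-1}$ and each $\dd u$ by $\eps$, so \eqref{eq:F} keeps its form, now with $\kappa=1$ and with $c_\eps=c/\eps$ in place of $c$. Multiplying all the $G_k$ by a constant $a$, and hence all the $\tG_k$ by $1/a$, does not change the Pfaffians either: $\omega$ is unchanged, each $X_u$ is multiplied by $a$, and each $Y_u$ by $1/a$. When $\varpi=\infty$ we do this with $a=1/c_\eps$. The rescaled functions are
\begin{equation}\label{eq:rescaled}
\begin{aligned}
G_k(z)&=\gamma_\eps(z)\,e^{s_k\Phi(\eps z)-h_k^\eps z}\,(1-\eps^2z^2)^{d_k},\\
\tG_k(z)&=\frac{1}{2z\gamma_\eps(-z)}\,e^{s_k\Phi(\eps z)-h_k^\eps z}\,(1-\eps^2z^2)^{-d_k}.
\end{aligned}
\end{equation}
Here $h_k^\eps=\eps(t_k-4s_k)/2$, and $\gamma_\eps(z)$ equals $(z+c_\eps)/z$ if $\varpi<\infty$ and $(1+z/c_\eps)/z$ if $\varpi=\infty$.

By \eqref{eq:scaling}, these functions converge locally uniformly to those of \eqref{eq:Glim}. In case (B), the masses of the atoms and the values of $1/G_k$ there converge as well. In any bounded region, the rescaled contours eventually coincide with the limiting ones. By convexity, their length in a disc of radius $R$ is at most $2\pi R$.

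\begin{lemma}\label{lem:bounds}
The following bounds hold on the rescaled contours.
\begin{enumerate}
\item For $k\ge1$, $|G_k|$ on narrow contours and $|\tG_k|$ on wide contours are at most $Ce^{-\delta|z|^3}$.
\item For $k>k'$, the functions $|G_k/G_{k'}|$ and $|G_k/\tG_{k'}|$ on narrow contours, and $|\tG_k/\tG_{k'}|$ and $|\tG_k/G_{k'}|$ on wide contours, are at most $Ce^{-\delta|z|^2}$. The last bound also holds for any two distinct sources, in either order.
\item For all $k$, $|\tG_k/G_k|\le C|z|$ on wide contours.
\item For $i\le0$, $|1/G_i|$ and $|1/\tG_i|$ are at most $Ce^{C|z|^2}$ on all contours.
\end{enumerate}
\end{lemma}

\begin{proof}
Before rescaling, each point of a contour is within $C\eps$ of the corresponding point of $\partial D^\pm$. Near these curves, $|\Phi'(z)|\le C|z|^2$ and the gradient of $\log|1-z^2|$ is at most $C|z|$. Put $\Xi(z)=\eps^{-2}\log|1-\eps^2z^2|$. Lemma \ref{lem:steep} gives, on the rescaled contours,
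\begin{gather*}
\eps^{-3}\Rea\Phi(\eps z)\le C-\delta|z|^3,\qquad\eps^{-1}|\Rea\Phi(\eps z)|\le C|z|,\qquad|\Xi(z)|\le C|z|^2,\\
\Xi(z)\le C-\delta|z|^2\ \text{ on narrow contours},\qquad\Xi(z)\ge\delta|z|^2-C\ \text{ on wide contours}.
\end{gather*}

The rational prefactors of $G_k$, $1/G_k$ and $1/\tG_k$ are $O(|z|)$ on all contours, and that of $\tG_k$ is bounded on wide contours. When $\varpi=\infty$, the last fact uses $|1-z/c_\eps|\ge1/4$, which holds on wide contours because $c\le1$ and $c_\eps\to\infty$.

Bounds (1) and (4) now follow from \eqref{eq:rescaled}, since $s_k\ge\delta\eps^{-3}$ for $k\ge1$ and $s_i=O(\eps^{-1})$ for $i\le0$. Bound (3) follows from $0\le d_k\le C\eps^{-2}$.

For (2), if $\tau_k>\tau_{k'}$ then $s_k-s_{k'}\ge\delta\eps^{-3}$, and the cubic term dominates. If $\tau_k=\tau_{k'}$, then $s_k-s_{k'}=O(\eps^{-1})$, and $\Phi$ contributes at most $e^{C|z|}$. In that case $\eta_k>\eta_{k'}\ge0$, so both numbers $d_k\pm d_{k'}$ exceed $\delta\eps^{-2}$. The exponent of $|1-\eps^2z^2|$ is $d_k\mp d_{k'}$ for the two ratios on narrow contours, and $-(d_k\mp d_{k'})$ for the two ratios on wide contours. Each ratio thus has Gaussian decay. For $\tG_k/G_{k'}$ with $k,k'\le0$ we only used $\eta_k+\eta_{k'}>0$, which gives the last assertion.
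\end{proof}

\subsection{Convergence of the Fredholm Pfaffian}\label{sec:conv}
After rescaling, every linear denominator in $\omega$ and $K$ is bounded away from zero, including at the atoms.

We first treat the two kinds of integrals without exponential decay: those in $B_{ii}$, and the third case of \eqref{eq:bracket}. Up to a constant, both have the form
\begin{equation}\label{eq:slow}
\int\Big(\frac1{(x+w)(x-w')}-\frac1{(x+w')(x-w)}\Big)\frac{\nu_k(dx)}{G_k(x)}=\int\frac{2x(w'-w)}{(x^2-w^2)(x^2-w'^2)}\,\frac{\nu_k(dx)}{G_k(x)},
\end{equation}
where $\pm w$ and $\pm w'$ are at distance at least $\delta$ from the support of $\nu_k$. This separation implies $|x\pm w|^{-1}\le C(1+|w|)/(1+|x|)$, and likewise for $w'$. By Lemma \ref{lem:bounds}(3), the integrand on $\Gamma_k$ is at most
\[
C(1+|w|)^3(1+|w'|)^3(1+|x|)^{-2}.
\]
So \eqref{eq:slow} converges to its limiting version by dominated convergence, and it is at most $C(1+|w|)^3(1+|w'|)^3$.

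Next, expand the operators $S_i$ in \eqref{eq:omega}. Each term has one prefactor $1/G_i$ or $1/\tG_i$ in each of the two variables. Every integration variable, other than that of $B_{ii}$, carries a ratio $\tG_j/\tG_i$ with $j>i$, or a ratio $\tG_j/G_i$ with $j\ne i$. By Lemma \ref{lem:bounds}(2) and (4), $\omega$ converges pointwise to its limiting version, and
\[
|\omega(v,v')|\le Ce^{C|v|^2+C|v'|^2}.
\]

Now consider \eqref{eq:bracket}. In the double integral, each variable carries a factor bounded by Lemma \ref{lem:bounds}(1), which dominates the growth of $\omega$. In the single integrals between different levels, the variable carries one of the ratios of Lemma \ref{lem:bounds}(2), times at most $Ce^{|z|}$. If $u\in\Gamma_k^-$, the variable belonging to $X_u$ is $u$ itself, so every entry containing $X_u$ has Gaussian decay in $u$. If $u\in\Gamma_k^+$, every entry containing $X_u$ has the factor $|e^{-u}|\le e^{-|u|/2}$.

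Hence all the entries of $K$ converge pointwise to those of the limiting kernel, and
\[
|\langle\md,\md'\rangle|\le C\,W(\md)W(\md'),\qquad W(X_u)=e^{-|u|/2},\quad W(Y_u)=(1+|u|)^3 .
\]
Hadamard's inequality gives
\[
\big|\Pf[K(u_a,u_b)]_{a,b=1}^\ell\big|\le C^\ell(2\ell)^{\ell/2}\prod_{a=1}^\ell(1+|u_a|)^3e^{-|u_a|/2}.
\]
After division by $\ell!$, this bound is integrable and summable, uniformly in $L$ and in $|\zeta_k|=2$. Dominated convergence gives $\FF^{\rm exp}\to\FF^{\rm lim}$.

The bounds pass to the limiting kernel and are locally uniform in the $h_k$. This proves that $\FF^{\rm lim}$ converges absolutely and is continuous. Theorem \ref{thm:limit} is thus proved under \eqref{eq:extra}.

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We first keep $\alpha\le1$ and remove the ordering of the thresholds. The argument is the slow decorrelation argument of \cite{CFP}. Put $r_k=k\lceil aL^{1/3}\rceil$ for $1\le k\le p$. If the constant $a$ is large enough, the numbers $t_k+4r_k$ are increasing. The points $(n_k+r_k,m_k+r_k)$ with these thresholds satisfy \eqref{eq:scaling} with the same limits, so the theorem holds for them.

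It suffices to show, for each $k$, that the events
\[
E=\{H(n,m)\le t\},\qquad E'=\{H(n+r,m+r)\le t+4r\}
\]
satisfy $\PP(E\triangle E')\to0$, where we have dropped the index $k$. The case $p=1$ is already proved. It shows that $\PP(E)$ and $\PP(E')$ tend to the same value $F(h)$ of a continuous function $F$.

Let $T$ be the passage time from $(n+2,m+1)$ to $(n+r,m+r-1)$ through sites $(n',m')$ with $n'-m'>n-m$. Then $H(n+r,m+r)\ge H(n,m)+T$. The variable $T$ has the law of the corner passage time to $(r-1,r-1)$ with $\alpha=1$. By \cite[Theorem 1.3]{BBCS}, $(T-4r)/r^{1/3}$ converges in law, so $\eps(T-4r)\to0$ in probability. For every $b>0$ we get
\[
\limsup_{L\to\infty}\PP(E'\setminus E)\le\lim_{L\to\infty}\PP\big(t<H(n,m)\le t+2b/\eps\big)=F(h+b)-F(h).
\]
Hence $\PP(E'\setminus E)\to0$. Since $\PP(E)-\PP(E')\to0$, we also have $\PP(E\setminus E')\to0$.

It remains to treat a subsequence along which $\alpha>1$, in which case $\varpi=\infty$. Multiplying the diagonal weights by $\alpha$ bounds all passage times from above by those of the model with $\alpha=1$. For a lower bound, use only off-diagonal sites, moving any diagonal starting point one step to the right and any diagonal endpoint one step down. After the shift $(n,m)\mapsto(n-1,m)$, this is again the model with $\alpha=1$, with all points displaced by $O(1)$. Both models satisfy \eqref{eq:scaling} with the same limits, so both bounds tend to $\FF^{\rm lim}$.
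\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:landscape}]
We use \cite[Theorem 1.1]{DZ}, which states the following. Take $\alpha=\frac12-2^{-4/3}\rho L^{-1/3}$, or a fixed $\alpha>1/2$ when $\rho=-\infty$. Map $(x,s)$ to the site $(\lfloor Ls+2^{5/3}L^{2/3}x\rfloor,\lfloor Ls\rfloor)$. Subtract from the passage time between two such sites twice their $\ell^1$ distance (up to rounding), and divide by $2^{4/3}L^{1/3}=2/\eps$. The result converges in law, uniformly on compact sets, to the continuous field $\mathcal L^\rho$.

Choose $\rho=-\varpi$, and choose points and thresholds satisfying \eqref{eq:scaling}. The centering between source $i$ and endpoint $k$ is $4(s_k-s_i)+O(1)$, and $-2\eps s_i\to h_i$. Therefore the variables $\frac\eps2(H(n_k,m_k)-4s_k)$ converge jointly in law to the maxima in the statement. By Theorem \ref{thm:limit}, the joint distribution function of these maxima equals $\FF^{\rm lim}$ at its continuity points. Since $\FF^{\rm lim}$ is continuous, they agree everywhere.
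\end{proof}

\end{document}
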